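\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FB}{\mathrm{FB}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\one}{\mathbf{1}}

\title{Insured Descending Prices\\ Optimally Coordinate Combinatorial Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When bidders must pay to learn their values, a descending auction lets them search at a guaranteed price. Its welfare guarantee depends on each bidder wanting only one item. We remove this restriction. In our auction bidders first raise item prices, paying a premium that insures them against being preempted, and then search in turn as the prices come back down. The rules use no information about the prior. For fractionally subadditive (XOS) valuations and arbitrary item-by-item search, every Bayes-Nash equilibrium attains half of the first-best welfare, however types are correlated. A sealed-bid version attains $1-1/e$ when types are independent. This is optimal: no mechanism with subexponential communication does better, even if bidders are obedient and already know their values. For subadditive valuations over $m$ items we obtain an $\Omega(1/\log\log m)$ fraction under any prior.
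\end{abstract}

\section{Introduction}

Weitzman (1979) showed how one buyer should search among options that are costly to inspect. Kleinberg, Waggoner and Weyl (2016), henceforth KWW, showed that a falling price leads competing buyers to search in nearly the same way. A bidder in a Dutch auction inspects only when she knows that she can have the item, and at what price. Every equilibrium attains $1-1/e$ of the first-best welfare, while sealed-bid and English auctions can waste almost all of it. With many items and bidders who each want one, KWW obtain $0.43$. They close by asking about richer forms of substitutability and about limited complementarity.

The question matters because firms hire many workers and acquire many targets. It is difficult because two needs conflict. Search calls for a dynamic auction, in which a bidder learns what is still available before she spends anything. But a dynamic auction also lets her rivals react to her. If she wants one item, their reaction comes too late. If she wants several, it can be ruinous, and sequential auctions can be arbitrarily inefficient even without search (Paes Leme, Syrgkanis and Tardos, 2012; Feldman, Lucier and Syrgkanis, 2013). The standard constant guarantees for combinatorial bidders therefore use simultaneous sealed bids (Christodoulou, Kov\'acs and Schapira, 2008; Syrgkanis and Tardos, 2013; Feldman et al., 2013), which is the format that search rules out. Section~\ref{negative} shows that the auction of KWW is caught in the same conflict.

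We let rivals react and insure each bidder against whatever they do. All prices start at zero. One at a time, bidders raise the prices of any items they like, paying half of each raise as a premium. The raises are then removed in reverse order. When a bidder's raise is removed, she may search and buy any unsold items at the prices she originally found. If an item is sold before her turn, she receives her full raise out of the proceeds. Thus a raise is both a toll on those who shop before her and a hedge against losing the item to them.

Our principal results, in Section~\ref{main}, concern fractionally subadditive (XOS) valuations, which include all submodular and gross substitutes valuations. Search may be optional, may have many stages, and may involve a choice among tests or investments. We require only that it proceed item by item, with independent outcomes given the bidder's type.
\begin{itemize}
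\item The auction just described attains $1/2$ of the first-best in every equilibrium, under every joint distribution of types (Theorem~\ref{open}).
\item With sealed bids and a random order, it attains $1-1/e$ in every equilibrium when types are independent (Theorem~\ref{sealed}).
\end{itemize}
Section~\ref{optimal} shows that $1-1/e$ cannot be improved without exponential communication, even if the prior is known, the bidders are obedient and there is no search. In the worst case, then, costly search and strategic behavior cost nothing beyond what limited communication already costs.

We know of no earlier auction that has a constant guarantee for such bidders with search and needs neither the prior nor exponential communication. Theorem~\ref{open} appears to be new even without search, where correlated types make simultaneous item auctions lose a polynomial factor (Feldman et al., 2013). For a single item with mandatory inspection, the guarantees of the Dutch auction remain stronger than ours.

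The closest guarantees assume a designer who knows the distributions. Without search, posted prices attain $1/2$ for XOS buyers (Feldman, Gravin and Lucier, 2015), and $1-1/e$ in random order (Ehsani et al., 2018). With search, a planner can attain $1-1/e$ for bipartite matching (Gamlath, Kale and Svensson, 2019), and Bowers, Lindgren and Waggoner (2025) attain $1/2$ for general search processes under a matroid constraint. Our auction also borrows several ideas. Its rising phase resembles the greedy algorithm of Dobzinski, Nisan and Schapira (2010). Its premium is a self-assessed tax in the sense of Posner and Weyl (2017), and the exponential schedule in the sealed version follows Ehsani et al. Transfers that guarantee an agent's payoff against others' behavior appear in Cs\'oka et al.\ (2024). Our contribution is to combine these so that self-interested bidders set adequate prices in every equilibrium.

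Section~\ref{extensions} treats subadditive valuations, complements and approximate best responses. Section~\ref{matching} gives an application to two-sided matching. Proofs that do not appear in the text are in the appendices.

\section{Preliminaries}

We first describe the model and then show how to divide the value of a search among the items searched. For a vector $y$ indexed by items, write $y(S)=\sum_{j\in S}y_j$. Let $z^+=\max\{z,0\}$.

\subsection{Model}

A set $M$ of $m$ items is for sale to $n$ bidders. Bidder $i$ privately knows her type $\theta_i$, and the profile $\theta$ is drawn from a joint prior. For each item $j$ she has a hidden \emph{state} $\omega_{ij}$. Given $\theta$, all states are independent, and the law of $\omega_{ij}$ depends only on $\theta_i$.

Her type also specifies the search actions she can take on each item. The \emph{record} of item $j$ is the list of actions she has taken on it and the signals they returned. An action on $j$ returns a signal determined by $\omega_{ij}$ and this record. The record determines which further actions on $j$ are allowed, their nonnegative costs, and whether she may buy $j$. Search is unobserved and may take place at any time. To avoid measurability questions, we take the sets of types, states and records to be finite.

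Her value $v_i(S)$ for a bundle depends on her type and on the states and records of the items in $S$, with $v_i(\emptyset)=0$. She is risk neutral, and her utility is value less search costs and net payments. Until Section~\ref{extensions} we assume that every realization of $v_i$ is XOS.

\begin{definition}
A valuation $v$ is \emph{XOS} if for every $S$ there are real numbers $(a_j)_{j\in S}$ with $a(S)=v(S)$ and $a(T)\le v(T)$ for all $T\subseteq S$.
\end{definition}

The private-value models of KWW have this form, whether inspection is mandatory, optional or multistage.

The benchmark is a planner who knows $\theta$, dictates every search action, sees every signal and allocates the items. Let $\FB(\theta)$ be the planner's greatest expected value net of search costs, and let $\FB=\E\,\FB(\theta)$. The \emph{welfare} of a strategy profile is likewise its expected value net of search costs. It equals the sum of the bidders' expected utilities and the auctioneer's expected revenue $\Rev$. We consider profiles with finite expected bids, and equilibrium means Bayes-Nash equilibrium with no refinement.

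\subsection{Unbundling a search}

A \emph{plan} for a given type is a possibly randomized rule for searching and then selecting a bundle, when all items are on offer. Let $S$ be the selected bundle and $C_j$ the amount spent searching item $j$. The plan has \emph{net value} and \emph{selection probabilities}
\[
W=\E[v(S)-C(M)],\qquad x_j=\Pr[j\in S].
\]

A plan may use what it learns about one item to decide about another, so it is not obvious how to follow it when only the items in $T$ remain. Define its \emph{restriction to $T$} as follows. For each $j\notin T$ the bidder draws a fictitious state from the correct distribution. She runs the plan, taking real actions on items in $T$ and imagining the others. She then takes the selected items that lie in $T$.

\begin{lemma}\label{unbundle}
The restriction to $T$ takes each $j\in T$ with probability $x_j$, and its net value is
\begin{equation}\label{F}
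F(T)=\E[v(S\cap T)-C(T)],
\end{equation}
where the expectation is under the original plan. If valuations are XOS, there are numbers $w_j$ such that $w(M)=W$ and $F(T)\ge w(T)$ for every $T$.
\end{lemma}

\begin{proof}
States are independent across items, so the mixed vector of real and fictitious states has the same law as the real one. The states, records and selection in the restricted run therefore have the same joint law as in the original run. The value of $S\cap T$ and the costs $C(T)$ depend only on items in $T$, whose states and records are real. This gives the first two claims.

For each realization of the original run, choose numbers $a_j$ supporting $v$ at $S$, and set $a_j=0$ outside $S$. Let $w_j=\E[a_j-C_j]$. Then $w(M)=W$, and $v(S\cap T)\ge a(T)$ gives $F(T)\ge w(T)$.
\end{proof}

We call $w_j$ the plan's \emph{stake} in item $j$. A missing item costs the bidder at most her stake in it, which is already net of search costs. This matters when those costs consume nearly all of the gross value.

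\begin{lemma}\label{benchmark}
For every $\theta$ there is a plan for each bidder $i$, with net value $W_i(\theta)$ and selection probabilities $x_{ij}(\theta)$, such that $\sum_iW_i(\theta)=\FB(\theta)$ and $\sum_i x_{ij}(\theta)\le1$ for every $j$.
\end{lemma}

\begin{proof}
Let bidder $i$ run the planner's optimal procedure for $\theta$, using fictitious states for the other bidders. Her states, records and bundle have the same joint law as under the planner, who assigns each item at most once.
\end{proof}

\section{A Falling Price Alone Is Not Enough}\label{negative}

KWW show that simultaneous and English auctions have no positive guarantee with search, even for one item. The natural remaining candidate is their uniform descending auction, modified so that a bidder may claim any set of unsold items at the clock price and stay in the auction. Sales are observed immediately, and others may respond at the same clock price.

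\begin{example}[Retaliation]\label{retaliation}
There are $L\ge2$ groups of items, and group $g$ contains $L^g$ items. All values are additive and commonly known. A strong bidder values each item of group $g$ at $L^{-g}$, so $\FB=L$. Two weak bidders value it at $L^{-g-1}$ if $g<L$, and at zero if $g=L$. They win ties against the strong bidder.

Each weak bidder plans to claim group $g<L$ when the clock reaches her value. If any item is sold off this schedule, she claims everything that remains. The strong bidder thus has only one chance to buy, and no single price is right for more than one group.
\end{example}

\begin{proposition}\label{dutchfails}
In Example~\ref{retaliation} the uniform descending auction has an equilibrium with welfare less than $(2/L)\,\FB$.
\end{proposition}

The equilibrium rests on a threat that is never carried out. Carrying it out would generate a great deal of revenue, but none of that revenue would reach the victim. Our auction changes this.

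\section{Insured Auctions Are Robust to Search}\label{main}

Both versions of the auction end in the same way.

\begin{definition}
Suppose the bidders are ordered, and bidder $i$ has a \emph{raise} $b_{ij}\ge0$ on each item and a \emph{premium rate} $\tau_i\in[0,1]$. Let $p_{ij}$ be the total raise on $j$ by the bidders who precede $i$. The \emph{insured descent} proceeds as follows.
\begin{enumerate}
\item Bidders take turns in reverse order. At her turn, bidder $i$ may search and then buy any unsold items, paying $p_{ij}$ for item $j$.
\item When $i$ buys $j$, every bidder $k$ whose turn is still to come receives $b_{kj}$.
\item Each bidder $i$ pays the auctioneer the premium $\tau_i\sum_j b_{ij}$.
\end{enumerate}
\end{definition}

The price of an item exactly covers the compensation that its sale triggers. Revenue is therefore the sum of the premiums. A bidder who raises nothing and buys nothing gets zero.

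\begin{lemma}\label{insurance}
Fix a plan for bidder $i$ with stakes $w_j$ and selection probabilities $x_j$. Suppose she has not searched before her turn and $b_{ij}\le(w_j-x_jp_{ij})^+$ for all $j$. Then she can play her turn so that her expected utility, conditional on the types and on everything that has happened before it, is at least $(1-\tau_i)\sum_jb_{ij}$.
\end{lemma}

\begin{proof}
Let $G$ be the set of items already sold, and let $T=\{j\notin G:b_{ij}>0\}$. Nothing so far has depended on her states, so they retain their original distribution. She follows the restriction of her plan to $T$. By Lemma~\ref{unbundle}, her expected gain net of search costs and prices is at least
\[
\sum_{j\in T}(w_j-x_jp_{ij})\ \ge\ \sum_{j\notin G}b_{ij}.
\]
She also receives $\sum_{j\in G}b_{ij}$ in compensation. Adding these and subtracting her premium gives the claim.
\end{proof}

The bound does not depend on $G$, so no behavior by those who shop before her can push her below it.

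\subsection{Open raises and arbitrary priors}

\begin{definition}
In the \emph{open insured auction} with rate $\tau$, bidders $1,\dots,n$ announce their raises publicly in that order. The insured descent follows, with $\tau_i=\tau$ for all $i$.
\end{definition}

\begin{theorem}\label{open}
For every joint prior, every equilibrium of the open insured auction with rate $1/2$ has welfare at least $\FB/2$.
\end{theorem}

\begin{proof}
Fix an equilibrium and let $P_j=\sum_i b_{ij}$, so that $\Rev=\frac12\E\,P(M)$. The prices $p_{ij}$ are set before bidder $i$ moves. She therefore knows them when she chooses her raises, and no deviation of hers changes them.

Consider the following deviation. She chooses a plan maximizing $W-\sum_jx_jp_{ij}$, which requires only her own type and these prices. She raises each item by $(w_j-x_jp_{ij})^+$ and plays as in Lemma~\ref{insurance}. This earns at least half of the maximum.

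Whatever the true profile $\theta$, the plan of Lemma~\ref{benchmark} was among those she compared. Her equilibrium utility $U_i$ thus satisfies
\[
U_i\ \ge\ \tfrac12\,\E\Big[W_i(\theta)-\sum_jx_{ij}(\theta)\,p_{ij}\Big].
\]
The right side may be evaluated in equilibrium play, where $p_{ij}\le P_j$. Summing over bidders and applying Lemma~\ref{benchmark},
\[
\sum_iU_i\ \ge\ \tfrac12\FB-\tfrac12\E\,P(M)\ =\ \tfrac12\FB-\Rev.\qedhere
\]
\end{proof}

\subsection{Sealed bids and independent types}

A raise placed early burdens many bidders, while a raise placed late burdens few. We can do better by drawing the order at random and charging accordingly. A bidder no longer knows her prices when she bids, so she submits a rule for computing her raises.

\begin{definition}
In the \emph{sealed insured auction}, bidders simultaneously submit two numbers for each item, $\hat w_{ij}\ge0$ and $\hat x_{ij}\in[0,1]$. Each bidder then draws an independent uniform \emph{rank} $r_i\in[0,1]$. In increasing order of rank, the auctioneer sets
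\[
b_{ij}=(\hat w_{ij}-\hat x_{ij}\,p_{ij})^+,\qquad \tau_i=1-e^{r_i-1}.
\]
The insured descent follows.
\end{definition}

\begin{theorem}\label{sealed}
If types are independent, every equilibrium of the sealed insured auction has welfare at least $(1-1/e)\,\FB$.
\end{theorem}

\begin{proof}
Fix an equilibrium. Let $P_j(r)$ be the total raise on $j$ by bidders of rank less than $r$. Since $\tau_i=\int_{r_i}^1e^{r-1}\,dr$,
\begin{equation}\label{revenue}
\Rev=\int_0^1e^{r-1}\sum_j\E\,P_j(r)\,dr.
\end{equation}

Let $P_j^{-i}(r)$ be the same total, recomputed from the other bidders' bids and ranks with $i$ left out. Processing a bid $(\hat w,\hat x)$ changes the price from $p$ to
\[
\max\{p,\ \hat w+(1-\hat x)p\}.
\]
This map is nondecreasing in $p$ and never lowers $p$. Leaving one such map out of a composition cannot increase the result, so
\begin{equation}\label{monotone}
P_j^{-i}(r)\le P_j(r).
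\end{equation}

Now define a plan for type $\theta_i$: draw fictitious types $\theta'_{-i}$ from the prior, and follow the plan of Lemma~\ref{benchmark} for $(\theta_i,\theta'_{-i})$. Let $\bar w_{ij}$ and $\bar x_{ij}$ be the stakes and selection probabilities of this randomized plan. They are functions of $\theta_i$ alone. By independence, $(\theta_i,\theta'_{-i})$ is distributed as $\theta$, so
\begin{equation}\label{feasible}
\sum_{i,j}\E\,\bar w_{ij}=\FB,\qquad \sum_i\E\,\bar x_{ij}\le1\quad\text{for every }j.
\end{equation}

Let bidder $i$ deviate by bidding $(\bar w_{ij}^{\,+},\bar x_{ij})$ and playing as in Lemma~\ref{insurance}. If her rank is $r$, she faces the prices $P_j^{-i}(r)$, her raises are $(\bar w_{ij}-\bar x_{ij}P_j^{-i}(r))^+$, and $1-\tau_i=e^{r-1}$. The other bids and ranks are independent of her type and rank. Lemma~\ref{insurance} therefore bounds her equilibrium utility by
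\[
U_i\ \ge\ \int_0^1e^{r-1}\sum_j\Big(\E\,\bar w_{ij}-\E\,\bar x_{ij}\cdot\E\,P_j^{-i}(r)\Big)\,dr.
\]
Apply \eqref{monotone}, sum over bidders, and use \eqref{feasible} and \eqref{revenue}:
\[
\sum_iU_i\ \ge\ \int_0^1e^{r-1}\Big(\FB-\sum_j\E\,P_j(r)\Big)\,dr\ =\ \Big(1-\frac1e\Big)\FB-\Rev.\qedhere
\]
\end{proof}

Neither proof restricts equilibrium behavior. Bidders may search early, overbid, speculate on items they do not want, or threaten one another.

\section{No Practical Auction Guarantees More}\label{optimal}

Dynamic Vickrey mechanisms have an efficient equilibrium, but KWW object that they ask bidders to report too much. With XOS bidders, this objection applies to every mechanism that improves on Theorem~\ref{sealed}.

In a \emph{protocol}, bidders send bits one at a time. Each bit may depend on the sender's type, the earlier bits and random coins. The next sender and the final allocation depend only on the bits and coins. Any strategy profile of any mechanism with finite messages is a protocol.

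\begin{theorem}\label{lower}
For every $\varepsilon>0$ there are $n$ and $c>0$ with the following property. For all large $m$ there is a prior with independent types, XOS valuations and no search, under which every protocol using at most $2^{cm}$ bits has welfare at most $(1-1/e+\varepsilon)\,\FB$.
\end{theorem}

Dobzinski, Nisan and Schapira (2010) proved this barrier for worst-case valuations, and Roughgarden (2014) used such barriers to limit the efficiency of equilibria. We need it for an independent prior, so Appendix~\ref{negapp} proves that version using their set systems. Proposition~\ref{finite} below shows that polynomially many bits suffice for the sealed insured auction.

Some restriction on search across items is also unavoidable. Suppose that one action costing $|A|-1$ could unlock a value of $1$ for each item in a set $A$. Net of that cost, the bidder would gain $1$ from all of $A$ and nothing from any proper part. A choice among such actions yields arbitrary monotone zero-one valuations. For these, every constant guarantee requires exponential communication in the worst case (Nisan, 2002).

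\section{Extensions}\label{extensions}

The next two extensions change only the premium rate. The last concerns imperfect play and finite messages. Proofs are in Appendix~\ref{extapp}.

\subsection{Subadditive valuations}

Suppose only that every realized valuation satisfies $v(S\cup T)\le v(S)+v(T)$ for disjoint $S$ and $T$. Full insurance may now be too expensive. A low premium rate makes it affordable, and a bidder can offset the resulting high prices by searching only a small random set of items. The right rate is unknown, so the auctioneer draws it at random. The proof adapts the telescoping argument of D\"utting, Kesselheim and Lucier (2020).

\begin{theorem}\label{subadditive}
Let $K=\lceil\log_2\log_2(4m)\rceil$. Draw $k$ uniformly from $\{0,\dots,K-1\}$, announce it, and run the open insured auction with rate $2^{-2^k}$. For subadditive valuations and every joint prior, every equilibrium has welfare at least $\FB/(4K)$.
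\end{theorem}

\subsection{Complements}

Suppose each bidder has a finite list of \emph{projects}, each requiring a nonempty set of at most $d$ items. States, search and XOS values attach to projects, as they previously did to items. The projects she completes must use disjoint sets of items that she has bought.

\begin{proposition}\label{complements}
In this model, for every joint prior, every equilibrium of the open insured auction with rate $1/(d+1)$ has welfare at least $\FB/(d+1)$.
\end{proposition}

\subsection{Approximate best response and finite messages}

\begin{proposition}\label{approx}
Let $\alpha\in[0,1]$. If every bidder obtains at least a fraction $\alpha$ of her best-response utility, each of the welfare guarantees above holds after multiplication by $\alpha$.
\end{proposition}

\begin{proposition}\label{finite}
Suppose that valuations are XOS and no single item is ever worth more than $H\ge1$. Let $1/\delta$ be an integer, and restrict all bids to multiples of $\delta$ that are at most $H$. In the sealed auction, reveal only the order of the ranks until the end. Then both auctions have equilibria. In the settings of Theorems~\ref{open} and~\ref{sealed} respectively, every equilibrium has welfare at least
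\[
\frac{\FB-nm\delta}{2}\qquad\text{and}\qquad\Big(1-\frac1e\Big)\frac{\FB-nm\delta}{1+n\delta}.
\]
Each bidder sends $O(m\log(2H/\delta))$ bits.
\end{proposition}

\section{Beyond Auctions}\label{matching}

KWW also propose a descending mechanism for two-sided matching, the Marshallian Match. Bowers and Waggoner (2022) prove that a variant attains $1/8$ of the first-best on any graph, provided values are nonnegative and cover inspection costs in expectation. For bipartite markets our auction improves on this and allows more general search.

Consider a one-to-one market in which agents on both sides search over potential partners, just as our bidders search over items. Assume that an agent of any type who is simply assigned a feasible partner has a nonnegative expected payoff, net of any inspection she must then perform. A public fair coin selects one side to bid. The agents on the other side serve as the items, and each bidder may buy at most one.

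\begin{corollary}
Every equilibrium attains at least $1/4$ of the first-best with the open insured auction. If types are independent, every equilibrium attains at least $\frac12(1-1/e)$ with the sealed insured auction.
\end{corollary}

\begin{proof}
Let $\FB_1$ and $\FB_2$ be the benchmarks that count only one side's values and search costs. A planner for either side can simulate the other side's signals, so $\FB\le\FB_1+\FB_2$. The deviations in Theorems~\ref{open} and~\ref{sealed} can be confined to plans that select at most one item. The theorems thus apply to the bidding side's utilities plus revenue. Given the types, the matching is independent of the other side's states, so that side contributes a nonnegative amount. Average over the coin.
\end{proof}

\section{Conclusion}

A guaranteed price protects the cost of one inspection. Insurance extends this protection to an entire search, and the premiums ensure that high prices are backed by revenue. Together they give the best worst-case welfare that limited communication permits for independent XOS bidders.

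We leave three questions open. We do not know whether $1-1/e$ is attainable under arbitrary priors, or whether a constant is attainable for all subadditive valuations with search. Our auction also takes $n$ consecutive turns. It does not need inspection to be instantaneous, but it offers no guidance on what to do when a deadline forces bidders to search in parallel.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Bowers, R., E. Lindgren and B. Waggoner (2025): ``Combinatorial Markov Search,'' preprint.

Bowers, R. and B. Waggoner (2022): ``High-Welfare Matching Markets via Descending Price,'' arXiv:2203.02023.

Christodoulou, G., A. Kov\'acs and M. Schapira (2008): ``Bayesian Combinatorial Auctions,'' \emph{ICALP}.

Cs\'oka, E., H. Liu, A. Rodivilov and A. Teytelboym (2024): ``A Collusion-Proof Efficient Dynamic Mechanism,'' working paper.

Dobzinski, S., N. Nisan and M. Schapira (2010): ``Approximation Algorithms for Combinatorial Auctions with Complement-Free Bidders,'' \emph{Mathematics of Operations Research}, 35.

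D\"utting, P., T. Kesselheim and B. Lucier (2020): ``An $O(\log\log m)$ Prophet Inequality for Subadditive Combinatorial Auctions,'' \emph{FOCS}.

Ehsani, S., M. Hajiaghayi, T. Kesselheim and S. Singla (2018): ``Prophet Secretary for Combinatorial Auctions and Matroids,'' \emph{SODA}.

Feldman, M., H. Fu, N. Gravin and B. Lucier (2013): ``Simultaneous Auctions Are (Almost) Efficient,'' \emph{STOC}.

Feldman, M., N. Gravin and B. Lucier (2015): ``Combinatorial Auctions via Posted Prices,'' \emph{SODA}.

Feldman, M., B. Lucier and V. Syrgkanis (2013): ``Limits of Efficiency in Sequential Auctions,'' \emph{WINE}.

Gamlath, B., S. Kale and O. Svensson (2019): ``Beating Greedy for Stochastic Bipartite Matching,'' \emph{SODA}.

Kleinberg, R., B. Waggoner and E. G. Weyl (2016): ``Descending Price Optimally Coordinates Search,'' arXiv:1603.07682.

Nisan, N. (2002): ``The Communication Complexity of Approximate Set Packing and Covering,'' \emph{ICALP}.

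Paes Leme, R., V. Syrgkanis and \'E. Tardos (2012): ``Sequential Auctions and Externalities,'' \emph{SODA}.

Posner, E. A. and E. G. Weyl (2017): ``Property Is Only Another Name for Monopoly,'' \emph{Journal of Legal Analysis}, 9.

Roughgarden, T. (2014): ``Barriers to Near-Optimal Equilibria,'' \emph{FOCS}.

Syrgkanis, V. and \'E. Tardos (2013): ``Composable and Efficient Mechanisms,'' \emph{STOC}.

Weitzman, M. L. (1979): ``Optimal Search for the Best Alternative,'' \emph{Econometrica}, 47.
\par}

\appendix

\section{Negative Result Proofs}\label{negapp}

\begin{proof}[Proof of Proposition~\ref{dutchfails}]
Let the weak bidders act as described, and let the strong bidder claim group $L$ at price zero, earning $1$. Neither weak bidder can buy an item for less than her value, because the other claims it first. Their utility of zero is therefore optimal.

The strong bidder can buy at only one price $t$. She can profitably obtain items of group $g<L$ only if $L^{-g-1}<t<L^{-g}$, and items of group $L$ only if $t<L^{-L}$. These intervals are disjoint and each group is worth $1$ to her, so she cannot earn more than $1$. Welfare is $(L-1)/L+1<2$.
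\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $\eta=\varepsilon/3$, and fix $n\ge2$ with $(1-1/n)^n\ge1/e-\eta$. Set $N=\lfloor e^{\eta^2m/n}\rfloor$ and $c=\eta^2/(8n^2)$. All limits below are as $m\to\infty$.

\medskip\noindent\emph{The instance.}
There are $N$ partitions $(A^\ell_1,\dots,A^\ell_n)$ of $M$ such that, for all distinct $\ell_1,\dots,\ell_n$,
\begin{equation}\label{cover}
\Big|\bigcup_iA_i^{\ell_i}\Big|\le(1-1/e+2\eta)\,m.
\end{equation}
To see this, assign each item of each partition to an independent uniformly random part. For a fixed tuple, each item belongs to the union independently with probability $1-(1-1/n)^n$. By Hoeffding's inequality, \eqref{cover} fails for some tuple with probability at most $N^ne^{-2\eta^2m}<1$.

Bidder $i$'s type is a set $X_i\subseteq\{1,\dots,N\}$ that contains each index independently with probability $\rho=N^{-1/(2n)}$. Her XOS valuation is
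\[
v_i(S)=\max_{\ell\in X_i}|S\cap A_i^\ell|,
\]
or zero if $X_i$ is empty. Some index lies in all the $X_i$ with probability $1-(1-N^{-1/2})^N$, which tends to $1$. Hence $\FB\ge(1-o(1))\,m$.

Take a protocol and fix its random coins. Extend it so that, after the allocation, each bidder announces an index in $X_i$ that attains her value, or says that $X_i$ is empty. The extended transcript $\Pi$ has at most $B=2^{cm}+n\lceil\log_2(N+1)\rceil$ bits. If the announced indices are distinct, \eqref{cover} bounds the welfare. Otherwise welfare is at most $m$. It suffices to show that two bidders announce the same index with probability $o(1)$.

\medskip\noindent\emph{Finding a common index is unlikely.}
Fix distinct bidders $i$ and $k$. Let $y_\ell(t)$ and $z_\ell(t)$ be the conditional probabilities of $\ell\in X_i$ and of $\ell\in X_k$, given the first $t$ bits. Both are martingales starting at $\rho$. The type profiles consistent with a partial transcript form a product set. Types therefore remain conditionally independent, and each bit changes only the posterior about its sender.

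Let $t_\ell$ be the first time that $y_\ell$ or $z_\ell$ is at least $\sqrt\rho$. If both bidders announce $\ell$, this time exists and $\ell\in X_i\cap X_k$. Let $E_\ell$ be the event that it exists and $y_\ell$ is the one that crosses. On this event $z_\ell(t_\ell)<\sqrt\rho$, so
\begin{equation}\label{cross}
\Pr[E_\ell,\ \ell\in X_i\cap X_k]=\E[\one_{E_\ell}\,y_\ell(t_\ell)\,z_\ell(t_\ell)]\le\sqrt\rho\ \E[\one_{E_\ell}\,y_\ell(t_\ell)].
\end{equation}
Let $D(y)=y\ln\frac y\rho+(1-y)\ln\frac{1-y}{1-\rho}$, which is convex and nonnegative. For large $m$ we have $\rho\le e^{-4}$, and then $y\ge\sqrt\rho$ implies
\[
D(y)\ \ge\ y\ln(y/\rho)-y\ \ge\ y.
\]
Optional stopping for the submartingale $D(y_\ell(t))$ now gives
\[
\E[\one_{E_\ell}\,y_\ell(t_\ell)]\ \le\ \E\,D\big(\Pr[\ell\in X_i\mid\Pi]\big)\ =\ I(\one_{\ell\in X_i};\Pi),
\]
where $I$ denotes mutual information. The indicators $\one_{\ell\in X_i}$ are independent, so these quantities sum over $\ell$ to at most $I(X_i;\Pi)\le B$.

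Sum \eqref{cross} over $\ell$ and add the symmetric case in which $z_\ell$ crosses first. The two bidders announce the same index with probability at most $2B\sqrt\rho$. The probability that any pair does so is at most $n^2B\,N^{-1/(4n)}$, which tends to zero by the choice of $c$. This bound is uniform in the coins.
\end{proof}

\section{Extensions}\label{extapp}

\subsection{Subadditive valuations}

\begin{proof}[Proof of Theorem~\ref{subadditive}]
Fix the announced rate $\tau$. After seeing her prices, a bidder who has not searched can choose her raises and a rule for playing her turn. Define her \emph{security level} as the supremum, over these choices, of her expected utility against the worst set $G$ of items sold before her turn. It depends only on $\tau$, her type and her prices. As in Theorem~\ref{open}, her equilibrium utility given $\tau$ is at least its expectation. To bound it from below we may use any plan, including one that depends on all of $\theta$.

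Fix $\theta$ and $i$, and take the plan of Lemma~\ref{benchmark}. By \eqref{F}, its function $F$ is subadditive on disjoint sets, and $F(\emptyset)=0$. Hence
\[
\bar F(T)=\max_{T'\subseteq T}F(T')
\]
is nonnegative, monotone and subadditive, with $\bar F(M)\ge W_i(\theta)$. Given any $T$, the bidder can obtain net value $\bar F(T)$ while taking each $j\in T$ with probability at most $x_{ij}(\theta)$, and taking nothing else.

Let $\Delta(q)$ be the set of distributions over subsets of $M$ that include each item with probability at most $q$. Define
\[
f_i(q)=\max_{\lambda\in\Delta(q)}\E_{R\sim\lambda}\,\bar F(R).
\]
Let $\lambda$ attain $f_i(\tau)$, and put $h(G)=\E_{R\sim\lambda}\,\bar F(R\setminus G)$. If $G$ is drawn independently from some $\mu\in\Delta(\tau)$, the law of $R\cap G$ lies in $\Delta(\tau^2)$. Subadditivity then gives
\[
\E_{G\sim\mu}\,h(G)\ \ge\ \E\,\bar F(R)-\E\,\bar F(R\cap G)\ \ge\ f_i(\tau)-f_i(\tau^2).
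\]
By linear programming duality,
\[
\min_{\mu\in\Delta(\tau)}\E_{G\sim\mu}\,h(G)=\max_{b\ge0}\ \min_{G\subseteq M}\big\{h(G)+b(G)-\tau\,b(M)\big\}.
\]

Let the bidder announce a maximizing $b$ as her raises. At her turn, let her draw $R\sim\lambda$ and search within $R\setminus G$. The expression in braces is her net value plus her compensation less her premium. She buys $j$ with probability at most $\tau x_{ij}(\theta)$, so her security level is at least
\[
f_i(\tau)-f_i(\tau^2)-\tau\sum_jx_{ij}(\theta)\,p_{ij}.
\]
Summed over bidders, the last term is at most $\tau P(M)$, the realized revenue. Welfare given $\tau$ is therefore at least $\E\sum_i\big(f_i(\tau)-f_i(\tau^2)\big)$.

Each rate in the lottery is the square of the preceding one, so the average over $k$ telescopes to
\[
\frac1K\,\E\sum_i\Big(f_i(1/2)-f_i\big(2^{-2^K}\big)\Big).
\]
Choosing $M$ or $\emptyset$ with equal probability shows that $f_i(1/2)\ge\bar F(M)/2$. Since $2^{-2^K}\le1/(4m)$, a set whose law is in $\Delta(2^{-2^K})$ is nonempty with probability at most $1/4$. Thus $f_i(2^{-2^K})\le\bar F(M)/4$. Each difference is at least $W_i(\theta)/4$, and the result follows.
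\end{proof}

\subsection{Complements}

\begin{proof}[Proof of Proposition~\ref{complements}]
Let $A_s$ be the set of items that project $s$ requires, and let $p_i(A_s)=\sum_{j\in A_s}p_{ij}$. Lemma~\ref{unbundle} applies with projects in place of items. Lemma~\ref{benchmark} holds with the constraint $\sum_i\sum_{s:\,j\in A_s}x_{is}(\theta)\le1$ for each item $j$.

Let bidder $i$ deviate to a plan maximizing $W-\sum_sx_s\,p_i(A_s)$. She sets $\beta_s=(w_s-x_s\,p_i(A_s))^+$ and raises item $j$ by $\sum_{s:\,j\in A_s}\beta_s$. Her premium is at most $\frac d{d+1}\sum_s\beta_s$.

At her turn she restricts the plan to the projects with $\beta_s>0$ whose items are all unsold. These yield at least the sum of their $\beta_s$. Every other project with $\beta_s>0$ has lost an item, and contributes at least $\beta_s$ to her compensation. Therefore
\[
U_i\ \ge\ \frac1{d+1}\,\E\Big[W_i(\theta)-\sum_sx_{is}(\theta)\,p_i(A_s)\Big].
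\]
The sum over bidders is at least $(\FB-\E\,P(M))/(d+1)$, and $\Rev=\E\,P(M)/(d+1)$.
\end{proof}

\subsection{Approximate best response and finite messages}

\begin{proof}[Proof of Proposition~\ref{approx}]
Let $U_i^*$ be bidder $i$'s best-response utility against an arbitrary profile. Each proof above uses equilibrium only to replace $U_i^*$ by $U_i$. It thus shows that $\sum_iU_i^*+\Rev\ge\gamma\,\FB$, where $\gamma$ is the stated guarantee. Since $\Rev\ge0$, welfare is at least $\alpha\sum_iU_i^*+\Rev\ge\alpha\gamma\,\FB$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite}]
After averaging the premiums over the ranks given their order, both games are finite. Equilibria exist by Nash's theorem. Every stake satisfies $w_j\le F(\{j\})\le H$, so the cap on bids excludes none of our deviations.

In the open auction, round each raise down to the grid. Lemma~\ref{insurance} still applies, and the bound on each bidder's utility falls by at most $m\delta/2$.

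In the sealed auction, round $\bar w_{ij}^{\,+}$ down and $\bar x_{ij}$ up. The resulting raise satisfies
\[
\bar w_{ij}-\delta-(\bar x_{ij}+\delta)\,p_{ij}\ \le\ b_{ij}\ \le\ (\bar w_{ij}-\bar x_{ij}\,p_{ij})^+.
\]
Lemma~\ref{insurance} again applies, and the proof of Theorem~\ref{sealed} gives
\[
\sum_iU_i+(1+n\delta)\,\Rev\ \ge\ (1-1/e)(\FB-nm\delta).
\]
Equilibrium utilities are nonnegative, so the left side is at most $1+n\delta$ times the welfare. Finally, each bidder sends at most $2m$ grid points and one subset of $M$.
\end{proof}

\end{document}
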